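\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{hypothesis}{Hypothesis}
\newtheorem*{mainthm}{Theorem \ref{thm:main}}
\newtheorem*{twothm}{Theorem \ref{thm:two}}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\PP}{\mathbb P}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}

\title{Triply transitive groups\\ of finite Morley rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every infinite triply transitive permutation group of finite Morley rank is $\PGL_2(K)$ acting on the projective line over an algebraically closed field $K$. Nothing is assumed about its definable simple sections.
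\end{abstract}

\section{Introduction}

According to the Cherlin--Zilber conjecture, every infinite simple group of finite Morley rank should be algebraic. This is a theorem for groups containing an infinite elementary abelian 2-subgroup \cite{ABC}. For the remaining groups most results carry an inductive hypothesis, since nobody can rule out simple sections of \emph{degenerate type}, that is, without involutions. One may still ask which algebraic groups can be recognised outright from the way they act.

Knop classified the multiply transitive actions of algebraic groups \cite{Kn}; the only triply transitive one is that of $\PGL_2$ on the projective line. In finite Morley rank this conclusion was known when the set is strongly minimal \cite{Hr} and when the action is sharply triply transitive \cite{Ne}. There are related results on split Zassenhaus groups \cite{DN} and on generic multiple transitivity \cite{BoC,AW}. For abstract groups even the sharp case is wild \cite{Te}. Borovik and Deloro \cite[\S3]{BoD} record that Knop's theorem has no counterpart in finite Morley rank, and regard it as unclear whether finding one would be substantially easier than a large part of the conjecture itself.

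We settle the triply transitive case in full.

\begin{mainthm}
Let $G$ be a triply transitive permutation group of finite Morley rank on an infinite set $X$. Then $(G,X)$ is definably equivalent to $(\PGL_2(K),\PP^1(K))$ for some algebraically closed field $K$.
\end{mainthm}

The general doubly transitive case contains the open problem of sharply doubly transitive groups, and we do not solve it. We do need the following analogue of a theorem of Hering on finite groups \cite{He}.

\begin{twothm}
Let $G$ be a doubly transitive permutation group of finite Morley rank on an infinite set $X$, in which every involution fixes exactly two points. Then $(G,X)$ is definably equivalent to $(\PGL_2(K),\PP^1(K))$ for some algebraically closed field $K$.
\end{twothm}

One step of our proof resembles the method used by Burdges and Deloro for Weyl groups of minimal connected simple groups \cite{BuD}. They lift an element of the Weyl group to a torsion element, and show that it centralises nothing in the torus. Otherwise the lift and the torus would fall into one connected solvable subgroup, where there is no Weyl group. They also exploit the fact that a subgroup whose conjugates cover the group generically must contain a maximal torus. Here the genericity argument puts a maximal 2-torus into each two-point stabiliser. The role of solvability is played by the remark that a connected group acts trivially on a finite set of fixed points. The Weyl group then acts freely on the torus, and this forces Pr\"ufer rank one (Proposition \ref{prop:weyl}). Lifts of Weyl group elements also control the one configuration of Pr\"ufer rank two which remains at the end.

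The main new difficulty is that a three-point stabiliser might be an arbitrary group of degenerate type, so that no local analysis is available. We get around this in \S\ref{sec:unique} by comparing ranks of generic orbits.

Some borrowings should be named. The use of 2-tori to study permutation groups goes back to Borovik and Cherlin \cite{BoC}. Lemma \ref{lem:three} adapts the first steps of Bender's analysis of strong embedding \cite{Be}. Lemma \ref{lem:BW} is a rank version of the Brauer--Wielandt formula. Lemma \ref{lem:split} does with elements of order 4 what Kerby did with elements of order 3 for sharply triply transitive groups \cite{Ke}.

Background is collected in \S\ref{sec:lit}. Theorem \ref{thm:two} is proved in \S\ref{sec:two}, and Theorem \ref{thm:main} in \S\ref{sec:main}. In \S\ref{sec:hom} we note that transitivity on unordered triples is enough.

\section{Literature}\label{sec:lit}

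The basic theory in \cite{BN} is used freely. All groups and actions are definable in one structure of finite Morley rank, and permutation groups are faithful. We write $G_{xy}$ for the pointwise stabiliser of $x$ and $y$, and $d(\cdot)$ for the definable hull. The rank of a tuple is the rank of its type over the parameters in use.

A permutation group is \emph{standard} if it is definably equivalent to $(\PGL_2(K),\PP^1(K))$ for a definable algebraically closed field $K$. By Fact \ref{f:nesin} this is a first-order property, so we may work in a saturated structure.

\subsection{Tori and involutions}

A \emph{2-torus} is a divisible abelian 2-group. A \emph{decent torus} is the definable hull of a divisible abelian torsion group.

\begin{fact}[{\cite[Chapters 6 and 10]{BN}, \cite{PW}}]\label{f:sylow}
Let $G$ be a group of finite Morley rank. Its Sylow 2-subgroups are locally finite and conjugate, and its maximal 2-tori are conjugate under $G^\circ$. If $S$ is a Sylow 2-subgroup, then $S^\circ$ is a central product of a 2-torus and a definable connected nilpotent group of bounded exponent. If $N$ is a definable normal subgroup, then $S\cap N$ and $SN/N$ are Sylow 2-subgroups of $N$ and $G/N$. For any 2-torus $T$ the group $N(T)/C(T)$ is finite.
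\end{fact}

We use the following consequences without comment.
\begin{itemize}
\item 2-elements and 2-tori lift from definable quotients. In particular a group containing an element which exchanges two points contains an involution.
\item A finite 2-group normalising a definable subgroup normalises one of its Sylow 2-subgroups, and so one of its maximal 2-tori.
\item If an involution $i$ normalises a definable subgroup $A$ without involutions, then the involutions of $Ai$ form a single $A$-class.
\end{itemize}
The Frattini argument also gives \emph{Witt's lemma}. If $G$ is $k$-transitive and $S$ is a Sylow 2-subgroup, or a maximal 2-torus, of a $k$-point stabiliser, then $N(S)$ is $k$-transitive on $\Fix(S)$.

A group has \emph{$2^\perp$ type} if it has no infinite elementary abelian 2-subgroup. This passes to definable sections. The Sylow 2-subgroups are then finite extensions of 2-tori, and they satisfy the normaliser condition. An involution $w$ acting on a 2-torus either inverts it or centralises a nontrivial subtorus, namely the image of $t\mapsto tt^w$.

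\begin{fact}\label{f:tori}
Let $G$ be a connected group of finite Morley rank.
\begin{enumerate}
\item[(i)] \cite[Theorem 1]{AB} The centraliser of a 2-torus is connected.
\item[(ii)] \cite[Theorem 1]{BuC} If $g\in G$ is generic, then $d(g)$ contains a maximal decent torus of $G$, and hence a maximal 2-torus.
\item[(iii)] \cite[Theorem 3]{BuC} If $G$ has $2^\perp$ type, then every 2-element $g$ lies in a 2-torus, and hence in every maximal 2-torus of $C(g)$.
\end{enumerate}
\end{fact}

So in a connected group of $2^\perp$ type, a maximal 2-torus $T$ contains all 2-elements of $C(T)$. If $T$ has Pr\"ufer rank one, then the Weyl group $N(T)/C(T)$ is a finite subgroup of $\mathbb Z_2^\times$ and has order at most 2. In that case $T$ has index at most 2 in a Sylow 2-subgroup.

\begin{fact}[{\cite[\S10.1]{BN}}]\label{f:dihedral}
Let $i,j$ be involutions in a group of finite Morley rank. Any involution of $d(ij)$ commutes with $i$ and $j$. If $d(ij)$ has no involution, then it is uniquely 2-divisible, and some involution of $d(i,j)$ conjugates $i$ to $j$.
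\end{fact}

In the second case, an involution $k$ commuting with $i$ and $j$ is the only involution of $d(ijk)=d(ij)\times\gen k$. The second case always holds in a group with no four-subgroup.

\begin{lemma}\label{lem:BW}
Let a four-group $V=\{1,i,j,k\}$ normalise a definable subgroup $A$ without involutions. Suppose that $i^A$, $j^A$ and $k^A$ all have rank $\nu$. Then
\[ \rk C_A(k)-\rk C_A(V)=\nu/2 \quad\text{and}\quad \rk A-\rk C_A(V)=3\nu/2 . \]
\end{lemma}

\begin{proof}
Take $i'\in i^A$ and $j'\in j^A$. They are not conjugate in $AV$, so $d(i'j')$ contains an involution $k'$. It lies in $Ak$ and commutes with both. Any element of $k^A$ which commutes with $i'$ and $j'$ also commutes with $k'$, and so equals $k'$. The elements of $i^A$ commuting with $k$ form the class $i^{C_A(k)}$, and similarly for $j$. Counting the triples $(i',j',k')$ gives $2\nu=\nu+2(\rk C_A(k)-\rk C_A(V))$. The second formula follows.
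\end{proof}

\subsection{Actions}

\begin{lemma}\label{lem:generic}
Let a connected group $G$ act on $X$, and let $A$ be the pointwise stabiliser of a finite tuple $\bar x$.
\begin{enumerate}
\item[(i)] If $A$ has finitely many orbits on $X$, then a generic element of $A^\circ$ has finitely many fixed points.
\item[(ii)] If a generic element of $A^\circ$ has finitely many fixed points, then a generic element of $G$ lies in a conjugate of $A$. In particular $A$ contains a maximal decent torus of $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), the pairs $(g,x)\in A\times X$ with $x^g=x$ form a set of rank $\rk A$. For (ii), consider the pairs $(g,\bar y)$ where $\bar y\in\bar x^G$, and $g$ fixes $\bar y$ and has finitely many fixed points. They form a set of rank $\rk G$, whose projection to $G$ has finite fibres. Now apply Fact \ref{f:tori}(ii).
\end{proof}

An infinite field of finite Morley rank has no proper infinite definable subfield. So a definable field automorphism with infinitely many fixed points is trivial.

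\begin{lemma}\label{lem:conn}
Let $G$ be a permutation group on an infinite set $X$. If $G$ is $k$-transitive with $k\ge2$, then so is $G^\circ$. If $G^\circ$ is standard, then $G=G^\circ$.
\end{lemma}

\begin{proof}
In the first case $G^\circ$ is transitive by primitivity, so $X$ and $X^k$ have degree one. The $G^\circ$-orbits on $k$-tuples of distinct points all have full rank, so there is only one. In the second case the stabiliser of $0,1,\infty$ in $G$ is a finite group of definable field automorphisms. Its fixed field is infinite, so it is trivial.
\end{proof}

\begin{fact}[{\cite{Ne}}]\label{f:nesin}
An infinite sharply triply transitive group of finite Morley rank is standard.
\end{fact}

\begin{fact}[{Zilber; \cite[\S9.1]{BN}}]\label{f:zilber}
Let $D$ be a definable group of automorphisms of an infinite abelian group $U$, transitive on $U\setminus\{0\}$. Let $A$ be an infinite definable central subgroup of $D$. Then $A$ generates a definable algebraically closed field $K\subseteq\operatorname{End}(U)$, over which $U$ has finite dimension and $D$ is linear.
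\end{fact}

\subsection{Algebraic sections}

Here $K$ is a definable algebraically closed field.

\begin{fact}[{\cite{MP}}]\label{f:MP}
A proper definable subgroup of $\PGL_2(K)$ is solvable-by-finite.
\end{fact}

\begin{fact}[{\cite[Corollary 1]{AC}}]\label{f:AC}
A perfect group of finite Morley rank which is a central extension of a simple algebraic group is itself algebraic.
\end{fact}

The next fact combines the main theorem of \cite{ABC} with the structure theory of $L$-groups in Chapter II of that book.

\begin{fact}[{\cite{ABC}}]\label{f:ABC}
Let $G$ be a connected group of finite Morley rank which is not of $2^\perp$ type. Then $G$ has a nontrivial definable connected normal subgroup which is either an elementary abelian 2-group or a quasisimple algebraic group in characteristic 2.
\end{fact}

\begin{fact}[{\cite{Wa}}]\label{f:wagner}
If $K$ has positive characteristic, then $K^\times$ is the definable hull of its torsion. So the maximal decent tori of a simple algebraic group over $K$ are its maximal tori.
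\end{fact}

\begin{fact}[{\cite[Satz 2]{Kn}}]\label{f:knop}
The only infinite triply transitive action of an algebraic group on the cosets of a closed subgroup is that of $\PGL_2$ on $\PP^1$.
\end{fact}

\section{Involutions with two fixed points}\label{sec:two}

This section is devoted to the following.

\begin{theorem}\label{thm:two}
Let $G$ be a doubly transitive permutation group of finite Morley rank on an infinite set $X$, in which every involution fixes exactly two points. Then $G$ is standard.
\end{theorem}

Throughout the section $G$ is a counterexample of least rank. By Lemma \ref{lem:conn} we may take it connected. Let $I$ be its set of involutions, and let $I_{xy}$ be the set of those fixing $x$ and $y$. Fix two points $0,\infty$ and put $D=G_{0\infty}$.

\subsection{Sylow subgroups}

\begin{lemma}\label{lem:sylow}
The group $G$ has $2^\perp$ type. A Sylow 2-subgroup $T$ of $D$ is a 2-torus of Pr\"ufer rank one. There is an involution $w$ which exchanges $0$ and $\infty$ and inverts $T$, and $T\gen w$ is a Sylow 2-subgroup of $G$.
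\end{lemma}

\begin{proof}
By double transitivity $G$ has involutions, and one of them, $w$, exchanges $0$ and $\infty$. It normalises a Sylow 2-subgroup $P$ of $D$. No involution fixes four points, so $C_P(w)$ acts faithfully on $\Fix(w)$ and has order at most 2. Hence $P^\circ$ is a 2-torus $T$ inverted by $w$. As $w$ centralises the involutions of $T$, the Pr\"ufer rank of $T$ is at most one.

Every elementary abelian 2-subgroup of $G$ has a subgroup of index at most 2 fixing two points. So $G$ has $2^\perp$ type, and its maximal 2-tori are nontrivial. Each of them centralises an involution and therefore fixes two points. Thus $T$ is a maximal 2-torus of $G$. It has index at most 2 in a Sylow 2-subgroup, so $P\gen w=T\gen w$ is one, and $P=T$.
\end{proof}

It follows that $T$ is a Sylow 2-subgroup of $G_\infty$, so $G_\infty$ has no four-subgroup. The involutions exchanging $0$ and $\infty$ form one $D$-class. By Fact \ref{f:tori}(iii), $G$ is transitive on $I$, and then also on ordered pairs of distinct commuting involutions. Each member of such a pair exchanges the fixed points of the other.

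\begin{lemma}\label{lem:three}
The group $G$ is triply transitive. For any point $a\ne0,\infty$, the group $L=G_{0\infty a}$ has no involutions and $L^\circ$ is transitive on $I_{0\infty}$.
\end{lemma}

\begin{proof}
Let $x,y,z$ be distinct, $p\in I_{zx}$ and $q\in I_{zy}$. As $G_z$ has no four-subgroup, an involution of $d(p,q)$ conjugates $p$ to $q$. It fixes $z$ and exchanges $x$ and $y$. So every point other than $0,\infty$ is fixed by a $D$-conjugate of $w$. The two fixed points of $w$ are exchanged by the involution of $T$. Hence $D$ is transitive on $X\setminus\{0,\infty\}$.

Given $p,p'\in I_{0\infty}$, choose $q\in I_{\infty a}$ and involutions $w_1,w_2\in G_\infty$ with $p^{w_1}=q=(p')^{w_2}$. Both exchange $0$ and $a$. So $w_1w_2$ lies in $L$, and it conjugates $p$ to $p'$. Finally $I_{0\infty}$ is a single $D^\circ$-class and has degree one, so $L^\circ$ is already transitive on it.
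\end{proof}

\subsection{Uniqueness of involutions}\label{sec:unique}

\begin{proposition}\label{prop:unique}
Any two points are fixed by exactly one involution.
\end{proposition}

Fix a four-group $V=\{1,i,j,k\}$ with $\Fix(i)=\{0,\infty\}$ and $\Fix(j)=\{a,b\}$, and put $L=G_{0\infty a}$. The group $C(V)$ preserves both pairs, and $V$ induces all four possible actions on them. So $C(V)=V\times C_L(V)$, and $C:=C^\circ(V)$ lies in $L^\circ$. Put
\[ m=\rk X,\qquad r=\rk I_{0\infty},\qquad n=\rk I=2m+r . \]
By Lemma \ref{lem:three}, $G$ is transitive on the pairs $(s,x)$ with $s\in I$ and $x^s\ne x$. So
\[ v=\rk\bigl(I_{x\,x^s}\cap C(s)\bigr) \]
does not depend on the pair. The involutions commuting with a given one then form a set of rank $m+v$. The orbit of $(i,j)$ has rank $3m+r+v$, while $\rk G=3m+\rk L$. Therefore
\begin{equation}\label{eq:C}
\rk C=\rk L-(r+v).
\end{equation}

The key point is that $C$ and $L^\circ$ have the same generic orbits.

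\begin{lemma}\label{lem:orbits}
We have $r=2v$. For generic $x\in X$, the orbit $x^C$ is a generic subset of $x^{L^\circ}$.
\end{lemma}

\begin{proof}
We first show that $2v\le r$. Let $\mathcal S$ be the set of involutions exchanging $0$ and $\infty$. The triples $(s,p,q)$ with $s\in\mathcal S$ and $p,q\in I_{0\infty}\cap C(s)$ form a set of rank $\rk\mathcal S+2v$. As $D$ has no four-subgroup, $s$ is the only involution of $d(pqs)$. So the map $(s,p,q)\mapsto(p,qs)\in I_{0\infty}\times\mathcal S$ is injective, and $2v\le r$.

Next we claim that if $(s,x,z)$ is generic in $I\times X^2$, then $(x,x^s,z,z^s)$ is generic in $X^4$. Since $I\times X^2$ has degree one, it is enough to exhibit one such generic triple. Take $(p,q)$ generic in $I^2$, with $\Fix(p)=\{x,y\}$ and $\Fix(q)=\{z,z'\}$. Then $(x,y,z,z')$ is generic in $X^4$. Also $p$ and $q$ do not commute, as $m+v<n$. By Fact \ref{f:dihedral} there are two cases.
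\begin{itemize}
\item Some involution $s$ conjugates $p$ to $q$. Then $\rk(s,p)=2n$, so $\rk(s,x,y)\ge 2n-r=n+2m$. The quadruple $(x,x^s,y,y^s)$ is a rearrangement of $(x,y,z,z')$.
\item Some involution $s$ commutes with $p$ and $q$. Then $x^s=y$ and $z^s=z'$. The pair $(p,q)$ has rank at most $2v$ over $(s,x,z)$, so $\rk(s,x,z)\ge 2n-2v\ge n+2m$.
\end{itemize}
This proves the claim.

Now fix a generic quadruple, with first point $x$ and pointwise stabiliser $P$. The group $P$ has no involutions. By the claim, the involutions which act on the quadruple as $(12)(34)$ form a set of rank $n+2m-4m=r$, and this set is a single $P$-class. The same holds for the other two double transpositions, because a rearranged generic quadruple is generic. Lifting a Sylow 2-subgroup, we obtain a four-group $V'=\gen{i',j'}$ acting regularly on the quadruple. Lemma \ref{lem:BW} gives
\[ \rk P-\rk C_P(V')=3r/2 . \]

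Choose $(i',j')$ generic in its $P$-class. The quadruple is determined by $(i',j',x)$, so $\rk(i',j',x)=4m+3r/2$. On the other hand, the triples made of two commuting involutions and a point form a set of rank $4m+r+v\le4m+3r/2$. Hence $r=2v$, and $x$ is generic over $V'$.

Let $\rho$ be the rank of the $L$-orbit of a generic point, so that $\rk P=\rk L-\rho$. The stabiliser of $x$ in $C(V')$ is $C_P(V')$. By \eqref{eq:C} its rank is $\rk L-\rho-3r/2=\rk C-\rho$. So the $C(V')$-orbit of a generic point has rank $\rho$. The same holds for the conjugate group $C(V)$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
Consider the definable subgroup
\[ J_1=\{g\in G: x^g\in x^{L^\circ}\text{ for generic }x\in X\}, \]
and put $J=J_1^\circ$. Then $J$ contains $L^\circ$ and is normalised by $N(L)$.

If $x$ is generic over $g$, then $x^g$ is generic too. When these two points lie in one $L^\circ$-orbit, their $C$-orbits are both generic in it by Lemma \ref{lem:orbits}, and therefore coincide. So we may replace $L^\circ$ by $C$ in the definition of $J_1$. Hence $N(V)$ also normalises $J$.

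We claim that $J$ has no involutions. Otherwise $V$ normalises a nontrivial 2-torus of $J$. The involution $s$ of this torus commutes with $V$, and so lies in $V$. For generic $x$ we get $x^s=x^c$ with $c\in C$. Then $x$ is fixed by $d(sc^{-1})$, which contains $s$ because $C$ has no involutions. This is absurd.

The involutions of $V$ are conjugate in $N(V)$, so their $J$-classes have a common rank $\nu$. Put $\eta=(\nu-r)/2$. We compute the ranks of some $J$-orbits.

By Lemma \ref{lem:three}, $I_{0\infty}\subseteq i^J$. Sending an involution to its fixed pair, we see that $(0,\infty)^J$ has rank $\nu-r=2\eta$. An element of $N(L)$ takes $(0,\infty)$ to $(0,a)$, so $(0,a)^J$ also has rank $2\eta$.

By Lemma \ref{lem:three} again, $J_{0\infty}=L^\circ C_J(i)$. So the orbit of $a$ under $J_{0\infty}$ is its orbit under $C_J(i)$. The class $j^{C_J(i)}$ equals $j^J\cap C(i)$, and it has rank $\nu/2$ by Lemma \ref{lem:BW}. Conjugating by $N(V)$ gives $I_{ab}\subseteq j^J$. So the map sending an element of $j^{C_J(i)}$ to its fixed pair has fibres of rank $v=r/2$. As $b=a^i$, the orbit of $a$ under $J_{0\infty}$ has rank $\nu/2-r/2=\eta$. In particular
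\[ \rk J=\rk L+3\eta . \]

Now let $\Delta=0^J$. The orbit of $a$ under $J_0$ has rank at least $\eta$, and $(0,a)^J$ has rank $2\eta$. So $\rk\Delta\le\eta$. On the other hand $j$ carries $\Delta$ to $\infty^J$, and $(0,\infty)^J$ has rank $2\eta$. So $\rk\Delta=\eta$.

Suppose $\eta>0$. By triple transitivity of $G$, the stabiliser in $J$ of \emph{any} three points has rank at most $\rk L$. So every $J$-orbit on triples of distinct points of $\Delta$ has rank at least $3\eta$. Since $\Delta^3$ has rank $3\eta$ and degree one, $J$ is triply transitive on $\Delta$. Then $J$ contains an involution, a contradiction.

Hence $\eta=0$ and $J=L^\circ$. So $i$ normalises $L^\circ$, and $L^\circ$ fixes $a^i$. As $L^\circ$ is transitive on $I_{0\infty}$, all elements of $I_{0\infty}$ agree at $a$. Conjugating by $D$, they agree at every point.
\end{proof}

\subsection{Sublines}

Write $i_{xy}$ for the involution fixing $x$ and $y$. It is central in $G_{xy}$. For distinct $x,y,z$, the involution in $d(i_{zx},i_{zy})$ which fixes $z$ and exchanges $x$ and $y$ is centralised by $G_{xyz}$. Hence it is the \emph{only} involution fixing $z$ and exchanging $x$ and $y$. In particular $L$ centralises $j$, and $C_D(j)=\gen i\times L$.

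\begin{lemma}\label{lem:subline}
Let $A\ne1$ be a subgroup of $G$ such that $F=\Fix(A)$ is infinite. Then $C(A)$ induces a standard group $\PGL_2(K)$ on $F$, where $K$ has characteristic other than 2. Moreover $C(A)$ has a definable subgroup $\Sigma_A$ which acts faithfully on $F$ as $\PGL_2(K)$, and which contains $i_{xy}$ for all distinct $x,y\in F$.
\end{lemma}

\begin{proof}
For distinct $x,y,z\in F$, the involution fixing $z$ and exchanging $x$ and $y$ commutes with $A$. So $C(A)$ is doubly transitive on $F$. The kernel $Z$ of this action has no involutions, so every involution of $C(A)/Z$ lifts to an involution $s$. The group $d(A)$ preserves $\Fix(s)$ and has no involutions, so $\Fix(s)\subseteq F$. As $C(A)<G$, the minimality of $G$ shows that $C(A)/Z$ is standard. The characteristic is not 2 because involutions have two fixed points.

The involutions $i_{xy}$ with $x,y\in F$ centralise both $A$ and $Z$. So $M=C^\circ(AZ)$ is a central extension of $\PGL_2(K)$, and $\Sigma_A=[M,M]$ is a definable perfect one. By Fact \ref{f:AC} it is algebraic. Its centre has no involution, so it is $\PGL_2(K)$. It contains an involution fixing any two given points $x,y$ of $F$, and this must be $i_{xy}$.
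\end{proof}

\begin{lemma}\label{lem:inverted}
If $g\in G$ is inverted by an involution $s$ and has infinitely many fixed points, then $g=1$.
\end{lemma}

\begin{proof}
Suppose $g\neq1$. Then $s$ normalises $C(g)$. By Lemmas \ref{lem:subline} and \ref{lem:conn} it acts on $\Fix(g)$ as an element of $\PGL_2(K)$, so it fixes some $z\in\Fix(g)$. Choose $x\in\Fix(g)$ with $x^s\ne x$. Both $s$ and $gs$ are involutions which fix $z$ and exchange $x$ and $x^s$. So they are equal, a contradiction.
\end{proof}

\begin{lemma}
The set $\Fix(L)$ is infinite.
\end{lemma}

\begin{proof}
Suppose first that $L$ is finite. Then $C_D(j)$ is finite, so $j$ inverts $D^\circ$ and $D^\circ$ is abelian. Thus $T$ is normal in $D$. The group $L$ has odd order, so it centralises $T$ and fixes the infinite set $a^T$ pointwise.

Now suppose that $L$ is infinite. It contains no nontrivial 2-torus. So by Lemma \ref{lem:generic}(ii), a generic $g\in L^\circ$ has infinitely many fixed points. Identify $\Fix(g)$ with $\PP^1(K)$ by Lemma \ref{lem:subline}, so that our points $0,\infty,a$ have coordinates $0,\infty,1$. Then $i$ acts as $x\mapsto-x$, and $L$ fixes $-1$.

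Let $\zeta\ne0,1,\infty$ be a point of this line fixed by $L$. The element $h=i\cdot i_{1\zeta}$ of $\Sigma_{\gen g}$ is nontrivial and commutes with $L$. Each of its two factors exchanges $\sqrt\zeta$ and $-\sqrt\zeta$. So $h$ fixes these two points, and commutes with the maximal 2-torus of $\Sigma_{\gen g}$ which fixes them. This torus acts freely on the rest of $X$. Therefore $\Fix(h)$ is either $\{\pm\sqrt\zeta\}$ or infinite, and Lemma \ref{lem:inverted} excludes the latter. So $L$ preserves $\{\pm\sqrt\zeta\}$, and having no involutions it fixes both points. Starting from $\zeta=-1$, we find that $L$ fixes all roots of unity of 2-power order.
\end{proof}

By Fact \ref{f:nesin}, $L\neq1$. Put $F=\Fix(L)$ and $\Sigma=\Sigma_L$. Then $j\in\Sigma$, and we may take for $T$ the Sylow 2-subgroup of $\Sigma\cap D$. So $T$ centralises $L$ and is inverted by $j$.

\subsection{Splitting}

\begin{lemma}\label{lem:central}
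The torus $T$ is central in $D$.
\end{lemma}

\begin{proof}
Otherwise $Z=T\cap Z(D)$ is finite, and it contains $i$. Let $t\in T$ have order $2|Z|$. We work in $\bar D\gen{\bar\jmath}=D\gen j/Z$. Here $\bar D$ has no four-subgroup, and all involutions outside $\bar D$ are conjugate to $\bar\jmath$.

Since $jZ=j^{\gen t}$, the preimage of $C_{\bar D}(\bar\jmath)$ is $C_D(j)\gen t=L\times\gen t$. So $\bar t$ is the only involution of $\bar D$ commuting with $\bar\jmath$. By conjugacy, every involution outside $\bar D$ commutes with exactly one involution of $\bar D$.

Let $p$ be any involution of $\bar D$. It is not conjugate to $\bar\jmath$, so some involution $q$ commutes with both. If $q\in\bar D$, then $p=q=\bar t$. If $q=\bar\jmath$, then again $p=\bar t$. Otherwise $\bar\jmath q$ is an involution of $\bar D$ commuting with both $q$ and $\bar\jmath$, so that $p=\bar\jmath q=\bar t$.

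Thus $\gen t$ is normal in $D$. The quotient $D/C_D(t)$ is a finite 2-group, so it is covered by the abelian group $T$. Hence $t$ is central, a contradiction.
\end{proof}

\begin{lemma}\label{lem:split}
The products of two involutions of $G_\infty$ form an abelian normal subgroup $U$ of $G_\infty$, which is regular on $X\setminus\{\infty\}$.
\end{lemma}

\begin{proof}
Let $t\in T$ have order 4. For $x\ne\infty$ let $t_x=t^g$, where $g\in G_\infty$ takes $0$ to $x$. This is well defined by Lemma \ref{lem:central}, and $t_x^2=i_{\infty x}$.

Any pair $x,y\neq\infty$ can be moved into $F$ by $G_\infty$. For $x,y\in F$, the elements $t_x$ and $t_y$ lie in the affine group $\Sigma_\infty$ and have the same linear part. So if none of $\alpha$, $\beta$, $\alpha+\beta$ is divisible by 4, then for all $x,y$ there is a point $z$ with $t_x^\alpha t_y^\beta=t_z^{\alpha+\beta}$. It follows that
\[ t_x^2t_y^2t_z^2=(t_x^2t_y)(t_yt_z^2)=t_{x'}^3t_{y'}^3=t_{z'}^2 \]
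for suitable points $x',y',z'$. In other words, a product of three involutions of $G_\infty$ is an involution.

Hence $U$ is a normal subgroup of $G_\infty$ which is inverted by $i$, and so is abelian. It is regular because $G_\infty$ is doubly transitive on $X\setminus\{\infty\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Identify $X\setminus\{\infty\}$ with $U$, written additively. By Fact \ref{f:zilber} and Lemma \ref{lem:central}, $U$ is a finite-dimensional vector space over a definable algebraically closed field $K$. The group $D$ acts linearly, and $T$ acts by scalars.

For $0\ne x\in U$ put $L_x=D_x$, $F_x=\Fix(L_x)$ and $\Sigma_x=\Sigma_{L_x}$. Then $F_x\setminus\{\infty\}$ is a subspace of $U$. The abelian group $\Sigma_x\cap D$ is transitive on its nonzero vectors and has a common eigenvector there, so the subspace is $Kx$. The unipotent elements of $\Sigma_x$ fixing $\infty$ lie in $U$. Thus the stabiliser of $\infty$ in $\Sigma_x$ is the affine group of $Kx$, and $\Sigma_x$ acts on $Kx\cup\{\infty\}$ as $\PGL_2(K)$.

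The involution $j$ carries $(\Sigma_x,F_x)$ to $(\Sigma_{x^j},F_{x^j})$ and exchanges $0$ and $\infty$. So
\[ (\lambda x)^j=\varphi_x(\lambda)^{-1}x^j \]
for some definable automorphism $\varphi_x$ of $K$. As $j$ inverts $T$, this automorphism has infinitely many fixed points, and is trivial. Regarding each $\lambda\in K^\times$ as a permutation of $X$ fixing $\infty$, we obtain $j\lambda j=\lambda^{-1}$.

It follows that $\lambda$ normalises both $U$ and $U^j$. The group $\gen{U,U^j}$ contains $\Sigma$, and hence $j$. So it also contains $jj^\lambda=\lambda^2$. Thus all scalars belong to $D$.

Finally, let $j'$ be any involution exchanging $0$ and $\infty$, and let $\lambda$ be an eigenvalue of $jj'\in D$. Then $jj'\lambda^{-1}$ is inverted by $j$ and has infinitely many fixed points. By Lemma \ref{lem:inverted}, $j'=j\lambda$. So both fixed points of $j'$ lie in $F=Ka\cup\{\infty\}$. But every point other than $0,\infty$ is fixed by some such $j'$. Hence $X=F$ and $L=1$, a contradiction.
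\end{proof}

\section{Triple transitivity}\label{sec:main}

We come to our main result.

\begin{theorem}\label{thm:main}
A triply transitive permutation group $G$ of finite Morley rank on an infinite set $X$ is standard.
\end{theorem}

By Lemma \ref{lem:conn} we may assume that $G$ is connected. Let us first reduce to $2^\perp$ type.

Suppose that a connected doubly transitive group $H$ has a quasisimple algebraic normal subgroup $N$. Then $Z(N)=1$, and $H=N\times C_H(N)$ by \cite[Theorem 8.4]{BN}. If $C_H(N)\neq1$, then $N$ is regular, and a point stabiliser permutes the nontrivial elements of $N$ transitively. This is impossible, so $H=N$.

Now suppose that $G$ is not of $2^\perp$ type, and let $N$ be the normal subgroup given by Fact \ref{f:ABC}.

If $N$ is algebraic, then $G=N$. By Lemma \ref{lem:generic} and Fact \ref{f:wagner}, a point stabiliser $G_x$ contains a maximal torus. The $G_x$-conjugates of this torus generate a closed subgroup which is normalised by $G_x$, but not by $G$. So $G_x$ is not Zariski dense. Being a maximal subgroup, it is closed, and Fact \ref{f:knop} shows that $G$ is standard.

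If $N$ is an elementary abelian 2-group, then it is regular, and $G_0$ is connected and doubly transitive on $N\setminus\{0\}$. So $G_0$ has involutions. It has no nontrivial 2-torus, since this would centralise $N$ by Fact \ref{f:sylow}. Hence Fact \ref{f:ABC} applies to $G_0$. Every involution of $G_0$ fixes a nonzero vector, so no elementary abelian 2-subgroup is regular on $N\setminus\{0\}$. Therefore $G_0$ is a simple algebraic group in characteristic 2.

A generic $g\in G_0$ has a maximal torus $\Theta$ as its definable hull. By Lemma \ref{lem:generic}, $C_N(\Theta)=C_N(g)$ is finite and nontrivial. But $C_N(\Theta)=C_N(\Theta_0)$ for some finite subgroup $\Theta_0\le\Theta$, necessarily of odd order. This centraliser is the image of $N$ under the endomorphism $\sum_{\theta\in\Theta_0}\theta$, so it is connected, a contradiction.

It remains to treat the following situation.

\begin{hypothesis}
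The group $G$ is connected, of $2^\perp$ type, and triply transitive on the infinite set $X$.
\end{hypothesis}

\subsection{Weyl groups}

The next proposition is where the Weyl group is shown to act freely.

\begin{proposition}\label{prop:weyl}
Let $H$ be a connected permutation group of $2^\perp$ type, transitive on an infinite set $\Omega$, with finitely many orbits on $\Omega^3$. If every involution of $H$ has finitely many fixed points, then $H$ is standard.
\end{proposition}

\begin{proof}
A nontrivial 2-subgroup $A$ has a finite fixed set, on which $C^\circ(A)$ acts trivially. In particular
\begin{equation}\label{eq:samefix}
\Fix(A)=\Fix(T)\quad\text{whenever $1\ne A\le T$ and $T$ is a 2-torus.}
\end{equation}
By Lemma \ref{lem:generic}, every two-point stabiliser contains a maximal 2-torus of $H$.

The generic orbit on $\Omega^2$ is symmetric, so $H$ contains an involution $w$. Let $x$ and $y$ be points exchanged by $w$. Then $w$ normalises a maximal 2-torus $T\ne1$ fixing $x$ and $y$, and lifts an element of its Weyl group.

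Any nontrivial 2-torus commuting with $w$ lies in a maximal 2-torus of $C(w)$, and this contains $w$. By \eqref{eq:samefix} its fixed set is $\Fix(w)$. So no nontrivial 2-torus commuting with $w$ fixes $x$. It follows that $w$ inverts $T$.

Thus $E=\{t\in T:t^2=1\}$ centralises $w$, and normalises a maximal 2-torus $T'$ of $C(w)$. A subtorus of $T'$ centralised by an involution $e\in E$ fixes $\Fix(e)$ pointwise. So it fixes $x$, and is trivial. Hence every involution of $E$ inverts $T'$. This forces $|E|=2$.

So $T$ has Pr\"ufer rank one, and $|N(T)/C(T)|=2$. By Witt's lemma $N(T)$ is transitive on $\Fix(T)$, while the connected group $C(T)$ acts trivially there. Hence $\Fix(T)=\{x,y\}$. By Fact \ref{f:tori}(iii) and \eqref{eq:samefix}, every involution fixes exactly two points. Every pair of points is the fixed set of a conjugate of $T$, so $H$ is doubly transitive. Now apply Theorem \ref{thm:two}.
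\end{proof}

\subsection{Lines}

A \emph{flat} is a set of at least three points which is the fixed set of a 2-subgroup of $G$. In particular $X$ is a flat. By the Baldwin--Saxl chain condition for point stabilisers, chains of flats have bounded length.

For a flat $F$, let $G_{(F)}$ be its pointwise stabiliser, and let $G^F$ be the group induced on $F$ by its setwise stabiliser. Any Sylow 2-subgroup of $G_{(F)}$ has fixed set exactly $F$.

\begin{lemma}\label{lem:flats}
Let $F$ be a flat, and let $A$ be a 2-subgroup of $G^F$ whose fixed set $F'$ has at least three points. Then $F'$ is a flat, and the centraliser of $A$ in $G^F$ has finitely many orbits on $(F')^3$.
\end{lemma}

\begin{proof}
By the chain conditions we may take $A$ finite. A Sylow 2-subgroup of the preimage of $A$ maps onto $A$ and contains a Sylow 2-subgroup of $G_{(F)}$. Inside it we find a finite subgroup $Y$ which maps onto $A$ and satisfies $\Fix(Y\cap G_{(F)})=F$. Then $\Fix(Y)=F'$. The group $C_G(Y)$ preserves $F$, and its image in $G^F$ centralises $A$. So it is enough to show that $C_G(Y)$ has finitely many orbits on triples of distinct points of $F'$.

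Let $L$ be the stabiliser of a base triple. Moving a triple of $F'$ to the base triple gives a homomorphism $Y\to L$, defined up to $L$-conjugacy. Two triples which give the same class lie in the same $C_G(Y)$-orbit. Every class is represented by a homomorphism into a fixed Sylow 2-subgroup $S$ of $L$. These homomorphisms fall into finitely many $S$-classes, because $S/S^\circ$ is finite and $H^1(Y,S^\circ)$ is finite for any action of $Y$ on the 2-torus $S^\circ$.
\end{proof}

A \emph{line} is the fixed set of a Sylow 2-subgroup of a three-point stabiliser. All lines are conjugate. Any three points of a flat lie on a line contained in that flat.

\begin{proposition}\label{prop:lines}
The lines are the minimal flats. They are infinite, and $G^\Omega$ is standard for every line $\Omega$.
\end{proposition}

\begin{proof}
Let $F$ be minimal among infinite flats. By Lemma \ref{lem:flats}, the group $(G^F)^\circ$ has finitely many orbits on $F^3$, and each nontrivial 2-element of $G^F$ has finitely many fixed points. Let $\Omega$ be an infinite orbit of $(G^F)^\circ$. The group induced on $\Omega$ is standard by Proposition \ref{prop:weyl}.

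Let $Y$ be a Sylow 2-subgroup of $G_{(F)}$. Extend it to a Sylow 2-subgroup $S$ of the stabiliser of three points of $\Omega$. The group $N_S(Y)$ preserves $F$, and hence $\Omega$. By Lemma \ref{lem:conn} it acts on $\Omega$ inside $\PGL_2(K)$, and therefore trivially. So its fixed set is an infinite flat, which equals $F$ by minimality. Thus $N_S(Y)=Y$, and $S=Y$ by the normaliser condition.

Therefore $F$ is a line. By Witt's lemma $G^F$ is triply transitive, so $\Omega=F$ and $G^F$ is standard. The remaining assertions follow by conjugacy.
\end{proof}

Let $f>0$ be the rank of a line. The corresponding field $K$ does not have characteristic 2, since $G$ has $2^\perp$ type.

\begin{lemma}\label{lem:rigid}
Let $\Omega$ be a line.
\begin{enumerate}
\item[(i)] A line which contains a generic subset of $\Omega$ equals $\Omega$.
\item[(ii)] If $L$ is the stabiliser of three points of $\Omega$, then distinct points of $\Omega$ lie in distinct $L$-orbits.
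\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $R$ be the subgroup of those elements of $G$ which fix a generic subset of $\Omega$ pointwise. By the chain condition, $\Fix(R)\cap\Omega$ is a finite intersection of generic subsets of $\Omega$, so it is nonempty. It is invariant under $G^\Omega$, so it is all of $\Omega$. If the line $\Fix(S)$ contains a generic subset of $\Omega$, then $S\le R$, and $\Omega\subseteq\Fix(S)$.

(ii) We have $\Omega=\Fix(S)$ for a Sylow 2-subgroup $S$ of $L$. By the Frattini argument, two points of $\Omega$ in one $L$-orbit lie in one $N_L(S)$-orbit. But $N_L(S)$ acts trivially on $\Omega$, as $G^\Omega$ is standard.
\end{proof}

\subsection{Beyond a line}

By Proposition \ref{prop:lines} it only remains to show that $X$ is a line. Suppose not. Let $F$ be minimal among the flats which are not lines, and put $H=G^F$. From now on fixed sets are taken in $F$ and centralisers in $H$. We record three properties.

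\begin{enumerate}
\item[(P1)] If a nontrivial 2-subgroup $A\le H$ fixes three points, then $\Fix(A)$ is a line, and $C^\circ(A)$ induces $\PGL_2(K)$ on it.
\item[(P2)] A nontrivial 2-element which fixes a line pointwise fixes no other point.
\item[(P3)] Every three-point stabiliser of $H$ contains an involution.
\end{enumerate}

Indeed (P1) follows from Lemma \ref{lem:flats} and the choice of $F$, since a definable subgroup of $\PGL_2(K)$ with finitely many orbits on triples has full rank. Then (P2) is immediate. For (P3), extend a Sylow 2-subgroup $Y$ of $G_{(F)}$ to a Sylow 2-subgroup $S$ of the stabiliser of the three points in $G$. As $F$ is not a line, $Y<S$. So $N_S(Y)>Y$, and $N_S(Y)$ acts nontrivially on $F$.

By (P1) and (P3), $H^\circ$ is doubly transitive on $F$. By Lemmas \ref{lem:flats} and \ref{lem:generic}, each two-point stabiliser contains a maximal 2-torus of $H$.

\begin{lemma}\label{lem:rank2}
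A maximal 2-torus $T$ of $H$ fixes exactly two points and has Pr\"ufer rank at least two.
\end{lemma}

\begin{proof}
Since $H$ involves $\PGL_2(K)$, we have $T\ne1$. If $T$ fixed three points, then by (P1) some 2-torus of $C(T)$ would act nontrivially on $\Fix(T)$. This contradicts maximality. So $\Fix(T)=\{0,\infty\}$, say.

Suppose that $T$ has Pr\"ufer rank one, and let $s$ be its involution. All involutions of $H^\circ$ are conjugate to $s$. If $s$ fixes just two points, then $H$ is standard by Theorem \ref{thm:two} and Lemma \ref{lem:conn}, contrary to (P3).

So $s$ fixes a line, and $C^\circ(s)$ involves $\PGL_2(K)$. A Sylow 2-subgroup of $C^\circ(s)$ containing $T$ is then larger than $T$, so it is a Sylow 2-subgroup of $H^\circ$. By Fact \ref{f:tori}(iii) applied in $C^\circ(s)$, its only involution is $s$. But by double transitivity some conjugate of $s$ exchanges $0$ and $\infty$, and it may be chosen to normalise $T$. So $H^\circ$ contains a four-group, a contradiction.
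\end{proof}

Let $s\in H$ be an involution fixing a line $\Omega$, and let $x\in F\setminus\Omega$. Write $B(s,x)\le\PGL_2(K)$ for the group induced on $\Omega$ by $C(s)_x$. By (P2), the 2-subgroups of $C(s)_x$ act faithfully on $\Omega$.

\begin{lemma}\label{lem:B}
Every point of $\Omega$ is fixed by an involution of $C(s)_x$. Moreover $C(s)_x$ contains a nontrivial 2-torus.
\end{lemma}

\begin{proof}
For $z\in\Omega$, the involution $s$ normalises the stabiliser of $x$, $x^s$ and $z$. By (P3) it centralises an involution of that stabiliser. This proves the first claim, and shows that $B=B(s,x)$ is infinite.

Now $s$ normalises a maximal 2-torus of $H$ which fixes $x$ and $x^s$. We are done unless $s$ inverts it. In that case $B$ contains a four-group, by Lemma \ref{lem:rank2}. It is enough to find a nontrivial 2-torus in $B$, so we may suppose that $B\neq\PGL_2(K)$.

By Fact \ref{f:MP}, $B^\circ$ is solvable, and so it fixes one or two points of $\Omega$. A four-group fixes none, so $B^\circ$ fixes two points, and $B$ preserves this pair. Give them coordinates $0$ and $\infty$. By the first claim $B$ contains $z\mapsto\lambda/z$ for every $\lambda\in K^\times$. Hence $B$ contains $K^\times$.
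\end{proof}

Call a line a \emph{root} of a maximal 2-torus $T$ if it is the fixed set of a nontrivial subtorus of $T$. Every root is $T$-invariant and contains the two fixed points of $T$.

\begin{lemma}\label{lem:roots}
A maximal 2-torus $T$ of $H$ has Pr\"ufer rank two, and it has three roots, which are the fixed sets of its three involutions. The group $H^\circ$ is triply transitive on $F$, and its involutions are all conjugate.
\end{lemma}

\begin{proof}
Take any $s$, $\Omega$, $x$ as above, and a nontrivial 2-torus $T_1\le C(s)_x$. It fixes $x$ and two points of $\Omega$, so $\Omega_1=\Fix(T_1)$ is a line other than $\Omega$. The involution $s$ acts nontrivially on $\Omega_1$, with two fixed points. Let $M$ be the stabiliser of these two points in $C^\circ(T_1)$, and let $T$ be an $s$-invariant maximal 2-torus of $M$. Then $T$ contains $T_1$, acts nontrivially on $\Omega_1$, and is maximal in $H$.

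The actions of $s$ and $T$ on $\Omega_1$ commute. So $\{tt^s:t\in T\}$ is a subtorus which centralises $s$ and acts nontrivially on $\Omega_1$. Together with $T_1$ it generates a torus of Pr\"ufer rank at least two acting on $\Omega$. As $\PGL_2(K)$ has Pr\"ufer rank one, some nontrivial subtorus $T_0\le T$ fixes $\Omega$ pointwise.

Thus $\Omega_0:=\Omega$ and $\Omega_1$ are roots of $T$. By (P2), $T$ acts faithfully on their union, so it has Pr\"ufer rank two. Each root is the fixed set of an involution of $T$, so there are at most three roots.

Let $\Fix(T)=\{0,\infty\}$. By (P1) and the Frattini argument, there is $j_0\in C(T_0)\cap N(T)\cap H^\circ$ which exchanges $0$ and $\infty$. If $j_0$ preserved a root other than $\Omega_0$, it would invert the action of $T_0$ on that root. This is impossible, because the action is faithful and $j_0$ centralises $T_0$. So there is a third root $\Omega_2$, and $j_0$ exchanges $\Omega_1$ and $\Omega_2$. By symmetry the three roots are conjugate in $H^\circ$, and so are the three involutions of $T$. By Fact \ref{f:tori}(iii), all involutions of $H^\circ$ are conjugate.

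Finally, any three points lie on the fixed line of some involution, by (P3). We have just seen that such a line is a root of some maximal 2-torus. By (P1), $H^\circ$ is triply transitive.
\end{proof}

Replace $H$ by $H^\circ$. Properties (P1)--(P3) still hold, and hence so does Lemma \ref{lem:B}. Keep the notation $T$, $T_0$, $j_0$, and let $s_\alpha$ be the involution of $T$ with fixed set $\Omega_\alpha$. Put $s=s_0$ and $\Omega=\Omega_0$.

\begin{lemma}\label{lem:Cs}
Every four-subgroup of $H$ lies in a maximal 2-torus, and so fixes exactly two points. The involutions of $C(s)$ other than $s$ form one $C(s)$-class. The group $C(T)$ is transitive on $\Omega_1\setminus\Omega$, and $C(s)$ is transitive on $F\setminus\Omega$.
\end{lemma}

\begin{proof}
We first show that $C(s)$ is connected. By the Frattini argument it is enough to consider $g\in C(s)\cap N(T)$. By Fact \ref{f:tori}(i), $j_0\in C(T_0)\le C^\circ(s)$. After multiplying by $j_0$, we may suppose that $g$ preserves each root.

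Since $T$ acts faithfully on the union of its roots, an element preserving each root centralises $T$ if it fixes $0$ and $\infty$, and inverts $T$ otherwise. In particular $j_0^2$ centralises $T$. If $g$ centralises $T$, then $g\in C(T)\le C^\circ(s)$. If $g$ inverts $T$, then $gj_0$ centralises the 2-torus $[T,j_0]$. This torus contains $s_1s_2=s$, so $gj_0\in C^\circ(s)$ by Fact \ref{f:tori}(i) again. Thus $C(s)$ is connected.

By Fact \ref{f:tori}(iii), each involution of $C(s)$ is now $C(s)$-conjugate into $T$. Also $s_1^{j_0}=s_2$. This gives the first two claims.

Let $M$ be the stabiliser of $0$ and $\infty$ in $C(s_1)$, and let $R$ be its kernel on $\Omega_1$. Then $M/R\cong K^\times$ is abelian, so $R\,d(T)$ is normal in $M$. The Frattini argument gives $M=R\,N_M(T)$. As $K^\times$ is connected, $C(T)$ covers $M/R$. So $C(T)$ is transitive on $\Omega_1\setminus\{0,\infty\}=\Omega_1\setminus\Omega$. By Lemma \ref{lem:B}, every point of $F\setminus\Omega$ is fixed by a $C(s)$-conjugate of $s_1$, and the last claim follows.
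\end{proof}

Fix $x\in F\setminus\Omega$ and put $B=B(s,x)$. For each $z\in\Omega$, choose an involution $s_z'\in C(s)_x$ fixing $z$, by Lemma \ref{lem:B}. Its fixed line $\Lambda_z$ contains $x$ and $x^s$, and meets $\Omega$ in $z$ and exactly one other point.

\begin{lemma}\label{lem:borel}
The group $B$ fixes a unique point of $\Omega$.
\end{lemma}

\begin{proof}
Suppose first that $B=\PGL_2(K)$. By Lemma \ref{lem:Cs}, the kernel of $C(s)$ on $\Omega$ is then transitive on $F\setminus\Omega$. Let $L$ be the stabiliser in $H$ of three points of $\Omega$. It contains this kernel, so by Lemma \ref{lem:rigid}(ii) it moves at most one point of $\Omega$. By Lemma \ref{lem:rigid}(i) it preserves $\Omega$, and so fixes $\Omega$ pointwise. By conjugacy, the stabiliser of $x$, $x^s$ and $z$ fixes $\Lambda_z$ pointwise. Hence $B_z$ fixes a second point of $\Omega$, a contradiction.

So $B^\circ$ is solvable by Fact \ref{f:MP}, and has a fixed point in $\Omega$. For each $z$, the four-group $\gen{s,s_z'}$ lies in a maximal 2-torus having $\Lambda_z$ as a root. Thus every $z\in\Omega$ is fixed by a nontrivial 2-torus of $B^\circ$. It follows that $B^\circ$ cannot fix two points. Its unique fixed point is fixed by $B$.
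\end{proof}

Call this point $\pi_s(x)$. We obtain a definable $C(s)$-equivariant map $\pi_s\colon F\setminus\Omega\to\Omega$, and likewise a map $\pi_k$ for every involution $k$ of $H$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We finish by counting involutions of $H$. Let $m=\rk F$, which exceeds $f$ because $F$ has degree one and contains three roots. Let $n$ be the rank of the set of involutions. By triple transitivity, the following sets of involutions have the indicated ranks:
\[
\begin{array}{lll}
\mathcal A: & \text{those fixing two given points,} & n+2f-2m;\\
\mathcal B: & \text{those exchanging two given points,} & n-m;\\
\mathcal L: & \text{those fixing three given points,} & n+3f-3m;\\
\mathcal J: & \text{those exchanging two given points and fixing a third,} & n+f-2m.
\end{array}
\]
Let $u$ be the rank of $s_1^{C(s)}$. This class maps equivariantly onto the involutions of $\PGL_2(K)$. So its elements fixing two given points of $\Omega$ form a set of rank $u-2f\geq0$, and those exchanging two given points of $\Omega$ form a set of rank $u-f$. By transitivity of $C(s)$ on $F\setminus\Omega$, the involutions of $C(s)_x$ form a set of rank
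\[ e=u+f-m . \]

\emph{Step 1: $n\ge 2u+m-2f$.}
Fix distinct points $y,y',z$. Let $\mathcal L$ consist of the involutions fixing all three, and $\mathcal J$ of those exchanging $y,y'$ and fixing $z$. Let $\mathcal K$ be the set of $k\in\mathcal J$ with $\pi_k(y)=z$. A pair $(k,y)$ determines the triple $(y,y^k,\pi_k(y))$, so $\rk\mathcal K=n+m-3m=n-2m$.

For $k\in\mathcal K$, all involutions $p,q$ of $C(k)_y$ lie in $\mathcal L$. No four-group fixes three points, so $d(pq)$ has no involution, and $k$ is the only involution of $d(pqk)$. Hence the map $(k,p,q)\mapsto(p,qk)\in\mathcal L\times\mathcal J$ is injective. This gives
\[ (n-2m)+2e\le(n+3f-3m)+(n+f-2m), \]
which is the desired inequality.

\emph{Step 2: $m\le 2f$.}
Let $\mathcal A$ and $\mathcal B$ refer to the pair $y,y'$. Involutions $p\in\mathcal A$ and $q\in\mathcal B$ are not conjugate in the setwise stabiliser of this pair. So they both commute with some $k\in\mathcal A\cup\mathcal B$.

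For a given $k\in\mathcal A$, the possible pairs $(p,q)$ form a set of rank at most $(u-2f)+(u-f)$. For a given $k\in\mathcal B$, both $p$ and $qk$ lie in $C(k)_y$, so the possible pairs form a set of rank at most $2e$. Therefore
\[ \rk\mathcal B\le 2u-3f \qquad\text{or}\qquad \rk\mathcal A\le 2e . \]
The first inequality reads $n\le 2u+m-3f$, and contradicts Step 1. The second reads $n\le2u$, and with Step 1 it gives $m\le2f$.

\emph{Step 3: a contradiction.}
Put $z_0=\pi_s(x)$ and $\Phi=\pi_s^{-1}(z_0)$. Then $\rk\Phi=m-f\le f$. For $z\in\Omega\setminus\{z_0\}$, the involution $s'_z$ fixes $z_0$, so $\Lambda_z\cap\Omega=\{z_0,z\}$. In particular these lines $\Lambda_z$ are pairwise distinct.

Consider the centraliser of a maximal 2-torus containing $s$ and $s'_z$. It lies in $C(s)$ and fixes $z_0$. By Lemma \ref{lem:Cs} it is transitive on $\Lambda_z\setminus\Omega$, which contains $x$. Hence $\Lambda_z\setminus\Omega\subseteq\Phi$.

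So the set $\Phi$, of rank at most $f$, contains cofinite subsets of infinitely many lines, each of rank $f$ and degree one. Two of these lines must share a generic subset, contrary to Lemma \ref{lem:rigid}(i).

Thus $X$ is a line, and $G$ is standard by Proposition \ref{prop:lines}.
\end{proof}

\section{Unordered triples}\label{sec:hom}

The ordering of the triples in Theorem \ref{thm:main} can be dispensed with.

\begin{corollary}
Let $G$ be a permutation group of finite Morley rank on an infinite set $X$. If $G$ is transitive on the three-element subsets of $X$, then $G$ is standard.
\end{corollary}

\begin{proof}
The group $G^\circ$ has finitely many orbits on three-element subsets, and hence on points. So some three-element subset lies inside one $G^\circ$-orbit. By hypothesis they all do, and $G^\circ$ is transitive. Therefore the set of ordered triples of distinct points has degree one. The $G$-orbits on it are permuted transitively by $\operatorname{Sym}(3)$, so they all have full rank and there is only one. Theorem \ref{thm:main} applies.
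\end{proof}

\end{document}
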